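\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bF}{\mathbb F}
\newcommand{\bL}{\mathbb L}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bV}{\mathbb V}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Mbar}{\overline{\cM}}
\newcommand{\Pbar}{\overline P}
\newcommand{\Ybar}{\overline Y}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

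\begin{document}

\title{Orbifold Betti Numbers of $\Mbar_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orbifold Euler characteristic of $\cM_{g,n}$ is the Euler characteristic of its level $\ell$ cover divided by the degree. We normalize each Betti number of the Deligne--Mumford compactification of this cover in the same way, and compute its limit as $\ell\to\infty$ for every $g$, every $n$ and every degree. The limits are rational. They are given by a sum over stable trees whose only numerical input is the Harer--Zagier formula, and they satisfy all-genus versions of Keel's recursion and of the Getzler--Manin functional equation. We also give closed formulas, numerical data and large genus asymptotics. In large genus the middle degree alone accounts for the Harer--Zagier number. As a consequence, for every odd prime $p$, the middle mod $p$ Betti number of the level $p$ mapping class group is at least $1-O(1/g)$ times the absolute value of its Euler characteristic.
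\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{From Euler characteristics to Betti numbers}

The Euler characteristics of the moduli spaces of curves are known in all genera, and their Betti numbers are not. In this work we compute the Betti numbers in all genera, to leading order in the level, for the moduli spaces of stable curves with level structure.

Let us review what is known. Harer and Zagier \cite{hz} proved that
\begin{equation}\label{eq-hz}
\chi(\cM_{1,1})=-\frac1{12},\qquad \chi(\cM_g)=\frac{B_{2g}}{2g(2g-2)}\quad(g\ge2).
\end{equation}
Bini and Harer \cite{bh} expressed $\chi(\Mbar_{g,n})$ as a sum over stable graphs with these numbers as input. Wang and Zhou \cite{wz} derived recursions and closed formulas for that sum. They also speculated on an ``orbifold motivic class'' that would refine the Euler characteristic and obey the same kind of Feynman rules.

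The obstacle to any refinement is the weight of a single vertex, that is, the cohomology of the open space $\cM_{g,n}$. It is understood in genus zero, where the Betti numbers of $\Mbar_{0,n}$ were found by Keel \cite{ke}, Getzler \cite{get} and Manin \cite{ma}. Otherwise the Betti numbers are known in low genus or low degree; see the survey \cite{la} and the recent work \cite{bcps}. For asymptotics in $n$, see \cite{ck}. Formula \eqref{eq-hz} shows that $\cM_g$ has superexponentially many cohomology classes, but does not tell us their degrees.

For the covers $M_g[\ell]$ given by level structures, Putman \cite{pu} computed the stable cohomology, and Fullarton and Putman \cite{fp} found many classes in the top degree. Reinecke \cite{re} proved that the mod $p$ cohomology of the compactified covers vanishes at infinite $p$-power level in degrees above $\lfloor 7g/2\rfloor-4$.

Let $\overline M_{g,n}[\ell]$ be the normalization of the coarse space of $\Mbar_{g,n}$ in $M_{g,n}[\ell]$. We define the \emph{orbifold Betti numbers} and the \emph{orbifold Poincar\'e polynomial} by
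\begin{equation}\label{eq-def}
\beta^k_{g,n}:=\lim_{\ell\to\infty}\frac{\dim H^k(\overline M_{g,n}[\ell];\bQ)}{|\Sp_{2g}(\bZ/\ell)|},
\qquad \Pbar_{g,n}(x):=\sum_k\beta^k_{g,n}x^k .
\end{equation}
We omit the index $n$ when $n=0$. In genus zero these are the ordinary Betti numbers. In positive genus they are different from the Betti numbers of $\Mbar_{g,n}$ itself, which we do not determine.

\subsection{The method}

We show that the Hodge class $\lambda$ acts with negligible rank on the cohomology of high level covers, because it is represented by a bounded cocycle. By the hard Lefschetz theorem, a pure Hodge module of geometric origin on $\cA_g$ then has almost all of its cohomology in one degree and one weight. This step adapts Gromov's argument \cite{gr} and uses L\"uck's approximation theorem \cite{lu}. Related vanishing statements for towers of projective varieties are studied in \cite{dl,ar}. The nonnegativity of Euler characteristics of perverse sheaves on $\cA_g$ is due to Arapura and Patel \cite{ap}; see also \cite{aw}.

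It follows that the unknown vertex weight in genus $g$ is a polynomial of degree at most $3g-3$, half of the a priori bound. Poincar\'e duality then fixes all of its coefficients but one, and \eqref{eq-hz} fixes the last. This use of a degree bound together with a duality is the one that defines Kazhdan--Lusztig polynomials \cite{kl,st}.

\subsection{Descriptions of the results}

\subsubsection{A formula in all genera}

Let $\cT_{g,n}$ be the set of stable trees of genus $g$ with $n$ labelled legs. A vertex $v$ has genus $g_v$ and valence $n_v$.

\begin{Theorem}\label{thm-main}
For $2g-2+n>0$ the limits \eqref{eq-def} exist and are rational, and
\begin{equation}\label{eq-tree}
\Pbar_{g,n}=\sum_{\Gamma\in\cT_{g,n}}\frac1{|\Aut(\Gamma)|}\prod_{v\in V(\Gamma)}P_{g_v,n_v},
\end{equation}
where the $P_{g,n}\in\bQ[x]$ are the unique polynomials with the following properties.
\begin{itemize}
\item[1)] $P_{0,3}=1$, $P_{1,1}=x/12$, and $P_{g,n+1}=(x^2+2gx+1-n)P_{g,n}$.
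\item[2)] For $g\ge2$, we have $\deg P_g\le3g-3$ and $P_g(-1)=\frac{B_{2g}}{2g(2g-2)}$.
\item[3)] For $g\ge2$, the sum \eqref{eq-tree} satisfies $\Pbar_g(x)=x^{6g-6}\Pbar_g(1/x)$.
\end{itemize}
\end{Theorem}

Theorem \ref{thm-rec} turns these conditions into an explicit recursion. For example,
\[
\Pbar_2=\frac{x^3}{1440},\qquad \Pbar_3=\frac{89x^6}{181440},\qquad
\Pbar_4=\frac{x^8+x^{10}}{4147200}+\frac{9257x^9}{21772800}.
\]
Graphs with loops do not contribute to the limit. Thus $\Pbar_{g,n}(-1)$ is the tree part of the Bini--Harer sum.

\subsubsection{Recursion in $n$ and a functional equation}

Keel's recursion and the Getzler--Manin equation extend to all genera; see Theorems \ref{thm-keel} and \ref{thm-manin}.

\subsubsection{Closed formulas}

The number $\beta_g^k$ is nonzero exactly for $|k-(3g-3)|\le\lfloor g/2\rfloor-1$. The upper end of this range agrees with Reinecke's bound. Theorem \ref{thm-range} gives the values at the two ends. For $g=2m$ both equal $m^{m-2}/(m!\,1440^m)$.

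\subsubsection{Large genus}

\begin{Theorem}\label{thm-large}
For each fixed $j\ge0$, as $g\to\infty$,
\[
\beta_g^{3g-3\pm j}=\frac{(j+1)^{j-1}}{j!}\Bigl(\frac{\pi^4}{1440\,g^4}\Bigr)^j\,|\chi(\cM_g)|\,\bigl(1+O(1/g)\bigr).
\]
Moreover, $\sum_k\beta^k_g=|\chi(\cM_g)|(1+O(1/g))$.
\end{Theorem}

\subsubsection{A consequence at fixed level}

Let $\Mod_g[p]$ be the level $p$ subgroup of the mapping class group.

\begin{Corollary}\label{cor-fixed}
There is an absolute constant $C$ such that for all $g\ge2$ and all odd primes $p$,
\[
\dim H^{3g-3}(\Mod_g[p];\bF_p)\ge(1-C/g)\,|\chi(\Mod_g[p])|.
\]
\end{Corollary}

\subsection{Plan of the paper}

In \S\ref{sec2} we state the known results that we use. In \S\ref{sec3} we construct the orbifold Poincar\'e polynomial of a space over $\cA_g$. We compute it for the moduli spaces of curves in \S\ref{sec4}, and study large genus in \S\ref{sec5}.

\section{Preliminaries on Level Structures and Hodge Modules}\label{sec2}

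In this section we fix notation and recall our tools. Varieties are complex and quasi-projective, and may be reducible. Cohomology has rational coefficients unless stated otherwise.

\subsection{Level structures}

Put $G=\Sp_{2g}(\bZ)$, $G_\ell=\Sp_{2g}(\bZ/\ell)$ and $N_g(\ell)=|G_\ell|$. For $\ell\ge3$, the moduli space $A_g[\ell]$ of principally polarized abelian varieties with a symplectic level $\ell$ structure is a smooth variety. It is a principal $G_\ell$-bundle over the stack $\cA_g$.

By a \emph{space over $\cA_g$} we mean a stack $\cX$ with a morphism to $\cA_g$ such that
\[
X[\ell]:=\cX\times_{\cA_g}A_g[\ell]
\]
is a variety for all $\ell\ge3$. The stack $\cM^{ct}_{g,n}$ of stable curves whose dual graph is a tree is an example, through the Torelli morphism. So are its strata $\cM_\Gamma$, $\Gamma\in\cT_{g,n}$.

A quantity depending on $\ell$ is called \emph{negligible} if it is $o(N_g(\ell))$ as $\ell\to\infty$ with $g$ fixed. A vector space is negligible if its dimension is.

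We write $A=A_g[3]$, and $A^*$ for its Satake compactification. The first Chern class $\lambda$ of the Hodge bundle extends to an ample class on $A^*$ \cite{bb}.

\subsection{Mixed Hodge modules}

We use the following parts of Saito's theory \cite{sa1,sa2}.

\begin{itemize}
\item[(H1)] For a morphism of varieties $f:X\to Z$, the perverse cohomology sheaves $\cH^k(f_!\bQ)$ are mixed Hodge modules of weights at most $k$. Their weight graded pieces are pure and semisimple. These constructions commute with \'etale base change, and the long exact sequences they induce are sequences of mixed Hodge structures. On a smooth variety, tensoring with a polarizable variation of Hodge structure of weight $w$ is exact and raises weights by $w$.
\item[(H2)] If $Y$ has only quotient singularities and $h:Y\to Z$ is projective, then $h_*\bQ\cong\bigoplus_jQ^j[-j]$ with $Q^j$ pure of weight $j$. If moreover $Z$ is projective with an ample class $\lambda$, then $H^a(Z,Q^j)$ is pure of weight $a+j$, and $\lambda^a:H^{-a}(Z,Q^j)\to H^a(Z,Q^j)$ is bijective for $a\ge0$.
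\end{itemize}

\subsection{Finite covers}

Let $Z$ be a variety, $\bL$ a local system on $Z$, and $S$ a constructible complex. A finite triangulation of a compactification shows that
\begin{equation}\label{eq-cover}
\dim H^*_c(Z,\bL)\le C_Z\rk\bL,\qquad \chi_c(Z,S\otimes\bL)=\chi_c(Z,S)\rk\bL,
\end{equation}
with $C_Z$ independent of $\bL$. By transfer, the first bound also holds for a stack with a finite \'etale cover by a variety, such as a stratum of $\Mbar_{g,n}$.

The next theorem is due to L\"uck \cite{lu} for nested sequences of levels. For arbitrary sequences see \cite{es,jz}.

\begin{Theorem}\label{thm-lueck}
Let $\Theta$ be a matrix over $\bZ[G]$. The dimension of its kernel over $\bQ[G_\ell]$, divided by $N_g(\ell)$, converges as $\ell\to\infty$ to the von Neumann dimension of its kernel over $L^2(G)$.
\end{Theorem}

We also need Meyer's signature cocycle.

\begin{Theorem}[\cite{me}]\label{thm-meyer}
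The class $4\lambda\in H^2(\cA_g)=H^2(G)$ is represented by a bounded homogeneous cocycle $\tau:G^3\to\bZ$.
\end{Theorem}

\section{Orbifold Poincar\'e Polynomials of Spaces over $\cA_g$}\label{sec3}

In this section we show that the normalized Betti numbers of a space over $\cA_g$ converge, weight by weight, to Euler characteristics of perverse sheaves. For $g=0$ the covers are trivial and there is nothing to prove, so we assume $g\ge1$ in \S\ref{sec-negl} and \S\ref{sec-tower}.

\subsection{Two negligible contributions}\label{sec-negl}

\begin{Lemma}\label{lem-boundary}
Let $\Ybar$ be a smooth projective variety, $D\subset\Ybar$ a simple normal crossings divisor, and $Y=\Ybar\setminus D\to\cA_g$ a morphism. Suppose that the monodromy around each component of $D$ has infinite order in $G$. Let $\Ybar[\ell]$ be the normalization of $\Ybar$ in $Y[\ell]$, and $D[\ell]$ the preimage of $D$. Then $\Ybar[\ell]$ has only quotient singularities, and $H^*(D[\ell])$ is negligible.

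The same conclusions hold for $\overline M_{g,n}[\ell]$ and the complement of $M^{ct}_{g,n}[\ell]$ in it.
\end{Lemma}

\begin{proof}
Locally along $D$, the cover is a disjoint union of quotients of Kummer covers of a polydisc. Hence it has quotient singularities. Moreover, the direct image of $\bQ$ restricts on each stratum $Z$ of $D$ to a local system of rank $N_g(\ell)/|I_Z|$, where $I_Z\subset G_\ell$ is the local monodromy group. This group contains the reduction of a fixed element of infinite order in $G$, so $|I_Z|\to\infty$. Now apply \eqref{eq-cover} to each stratum.

The same argument applies to the smooth stack $\Mbar_{g,n}$, stratified by dual graphs. A curve outside $\cM^{ct}_{g,n}$ has a nonseparating node, whose Dehn twist acts on homology by a nontrivial transvection. Passing to coarse spaces does not change rational cohomology.
\end{proof}

\begin{Lemma}\label{lem-rank}
For any variety $Y$ over $\cA_g$, the rank of multiplication by $\lambda$ on $H^*(Y[\ell])$ is negligible.
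\end{Lemma}

\begin{proof}
Replace $Y$ by a homotopy equivalent finite simplicial complex $K$ with ordered vertices. Let $\widetilde K\to K$ be the principal $G$-cover, and choose an equivariant map $\gamma$ from the vertices of $\widetilde K$ to $G$. With $\tau$ as in Theorem \ref{thm-meyer}, put
\[
c(v_0,v_1,v_2)=\tau(\gamma v_0,\gamma v_1,\gamma v_2),\qquad
\eta(v_0,v_1)=\tau(1,\gamma v_0,\gamma v_1).
\]
The cochain $c$ is invariant and represents $4\lambda$ on $K$. The cochain $\eta$ is bounded, and the cocycle identity gives $\delta\eta=c$.

Let $\delta_k$ be the coboundary on $k$-cochains. For a $k$-cochain $\alpha$ and a $(k+1)$-cochain $\alpha'$, put
\[
\Theta_k(\alpha,\alpha')=(\delta\alpha,\ c\cup\alpha+\delta\alpha').
\]
These operators are given by matrices over $\bZ[G]$. On the level $\ell$ cover,
\begin{equation}\label{eq-rank}
\rk(\lambda:H^k\to H^{k+2})=\dim\ker\delta_k+\dim\ker\delta_{k+1}-\dim\ker\Theta_k .
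\end{equation}
On square summable cochains of $\widetilde K$, the sequence of Hilbert $G$-modules
\[
0\to\ker\delta_{k+1}\to\ker\Theta_k\to\ker\delta_k\to0
\]
is exact. Indeed, a square summable cocycle $\alpha$ lifts to $(\alpha,-\eta\cup\alpha)$, which is square summable because $\eta$ is bounded. The von Neumann dimension is additive in exact sequences. So Theorem \ref{thm-lueck} shows that \eqref{eq-rank} is negligible.
\end{proof}

\subsection{Hodge modules along the congruence tower}\label{sec-tower}

Let $\bL_\ell$ be the direct image of $\bQ$ under $A\times_{\cA_g}A_g[\ell]\to A$. It is a local system of rank $N_g(\ell)$.

\begin{Proposition}\label{prop-vanish}
Let $f:X\to A$ be a morphism of varieties, and let $S=\gr^W_m\cH^k(f_!\bQ)$. Then $\gr^W_wH^a_c(A,S\otimes\bL_\ell)$ is negligible unless $(a,w)=(0,m)$.
\end{Proposition}

\begin{proof}
First consider a projective morphism $h:Y\to A$ with $Y$ smooth and connected, and write $h_*\bQ=\bigoplus Q^j[-j]$. Choose a smooth projective compactification $\Ybar$ with simple normal crossings boundary $D$ such that $h$ extends to $\bar h:\Ybar\to A^*$. Since $h$ is proper, $\bar h(D)$ is disjoint from $A$.

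The monodromy around a component of $D$ lies in the torsion-free level $3$ subgroup. If it were trivial, the period map on a transversal punctured disc would extend over the puncture with values in $A$ \cite[Theorem 9.5]{gri}. So it has infinite order, and Lemma \ref{lem-boundary} applies.

By Poincar\'e duality on $\Ybar[\ell]$, the kernel of $H^*(\Ybar[\ell])\to H^*(Y[\ell])$ has dimension at most $\dim H^*(D[\ell])$. Lemmas \ref{lem-boundary} and \ref{lem-rank} therefore show that $\lambda$ has negligible rank on $H^*(\Ybar[\ell])$.

Apply (H2) to $\Ybar[\ell]\to A^*$, and call the summands $\overline Q{}^j_\ell$. Their restrictions to $A$ are $Q^j\otimes\bL_\ell$. By the hard Lefschetz theorem, for $a\ne0$ the dimension of $H^a(A^*,\overline Q{}^j_\ell)$ is at most the rank of $\lambda$, so it is negligible. For $a=0$ this group is pure of weight $j$. By proper base change, $H^a(A^*\setminus A,\overline Q{}^j_\ell)$ is a summand of $H^{a+j}(D[\ell])$. Hence
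\[
H^a_c(A,Q^j\otimes\bL_\ell)\longrightarrow H^a(A^*,\overline Q{}^j_\ell)
\]
has negligible kernel and cokernel. This proves the assertion for $Q^j$ and for all of its direct summands.

For general $X$, it suffices to show that every simple subquotient of $\cH^k(f_!\bQ)$ is a summand of some such $Q^j$. Choose a smooth dense open subset $U\subset X$, and embed it as a dense open subset in a smooth variety $Y$ projective over $A$. The varieties $X\setminus U$ and $Y\setminus U$ have smaller dimension than $X$. The claim follows by induction from the exact triangles of the pairs $(X,U)$ and $(Y,U)$.
\end{proof}

For a space $\cX$ over $\cA_g$, let $f_\ell:X[\ell]\to A_g[\ell]$ be the projection, and put
\[
S^{k,m}_\ell(\cX):=\gr^W_m\cH^k(f_{\ell!}\bQ).
\]

\begin{Theorem}\label{thm-limit}
The rational number $\beta^{k,m}(\cX):=\chi_c(A_g[\ell],S^{k,m}_\ell(\cX))/N_g(\ell)$ does not depend on $\ell\ge3$, and
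\[
\lim_{\ell\to\infty}\frac{\dim\gr^W_mH^k_c(X[\ell])}{N_g(\ell)}=\beta^{k,m}(\cX).
\]
\end{Theorem}

\begin{proof}
The modules $S^{k,m}_\ell$ and $S^{k,m}_3$ have the same pullback to $A\times_{\cA_g}A_g[\ell]$. Independence of $\ell$ follows from \eqref{eq-cover}. It also follows that $H^a_c(A_g[\ell],S^{k,m}_\ell)$ is a summand of $H^a_c(A,S^{k,m}_3\otimes\bL_\ell)$. By Proposition \ref{prop-vanish}, this cohomology is negligible outside degree $0$ and weight $m$. Taking Euler characteristics, we see that the part of degree $0$ and weight $m$ has dimension $\beta^{k,m}(\cX)N_g(\ell)$, up to a negligible error.

Now compute $H^*_c(A_g[\ell],\cH^k(f_{\ell!}\bQ))$ by the spectral sequence of the weight filtration. Then compute $H^*_c(X[\ell])$ by the perverse Leray spectral sequence
\[
H^a_c\bigl(A_g[\ell],\cH^k(f_{\ell!}\bQ)\bigr)\Longrightarrow H^{a+k}_c(X[\ell]).
\]
Both are spectral sequences of mixed Hodge structures, and each differential changes $a$. So each differential has negligible source or target, and the theorem follows.
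\end{proof}

\subsection{The orbifold Poincar\'e polynomial}

\begin{Definition}\label{def-P}
For a space $\cX$ over $\cA_g$, put
\[
P(\cX):=\sum_{k,m}(-1)^{k+m}\beta^{k,m}(\cX)\,x^m,\qquad
\|\cX\|:=\sum_{k,m}\beta^{k,m}(\cX).
\]
We write $P_{g,n}:=P(\cM_{g,n})$.
\end{Definition}

By Theorem \ref{thm-limit}, $P(\cX)$ is the normalized limit of the virtual Poincar\'e polynomials of the $X[\ell]$. Hence $P$ is additive over stratifications, and its value at $x=-1$ is the orbifold Euler characteristic. Likewise $\|\cX\|$ is the normalized limit of $\dim H^*_c(X[\ell])$. It bounds the absolute value of every coefficient of $P(\cX)$.

\begin{Proposition}\label{prop-degree}
Let $\cX$ be $\cM_{1,1}$ or $\cM_g$ with $g\ge2$, and let $d=\dim\cX$. Then $\beta^{k,m}(\cX)=0$ unless $m\le k\le d$. In particular $\deg P(\cX)\le d$, and the coefficient $\iota_g$ of $x^d$ in $P(\cX)$ is nonnegative.
\end{Proposition}

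\begin{proof}
The condition $m\le k$ is part of (H1). By the Torelli theorem, $f_\ell$ is quasi-finite. Thus $f_{\ell!}\bQ$ is a sheaf with support of dimension $d$, and it has no perverse cohomology in degrees above $d$. Finally, $\iota_g=\beta^{d,d}(\cX)$ is a limit of nonnegative numbers.
\end{proof}

\begin{Proposition}\label{prop-point}
For $2g-2+n>0$ we have
\[
P_{g,n+1}=(x^2+2gx+1-n)P_{g,n},\qquad \|\cM_{g,n+1}\|\le(2g+2+n)\|\cM_{g,n}\|.
\]
\end{Proposition}

\begin{proof}
Let $\pi:\mathcal C\to\cX=\cM_{g,n}$ be the universal curve, and let $\bV$ be the standard variation of weight $1$ and rank $2g$ on $A_g[\ell]$. At level $\ell$ we have $\pi_*\bQ=\bQ\oplus f_\ell^*\bV[-1]\oplus\bQ(-1)[-2]$. The projection formula and (H1) give
\[
S_\ell^{k,m}(\mathcal C)=S_\ell^{k,m}(\cX)\oplus\bigl(S_\ell^{k-1,m-1}(\cX)\otimes\bV\bigr)\oplus S_\ell^{k-2,m-2}(\cX)(-1).
\]
By \eqref{eq-cover}, $P(\mathcal C)=(1+2gx+x^2)P(\cX)$ and $\|\mathcal C\|=(2g+2)\|\cX\|$. The space $\cM_{g,n+1}$ is the complement of $n$ disjoint sections in $\mathcal C$, and both statements follow.
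\end{proof}

\section{Results for $\Pbar_{g,n}(x)$}\label{sec4}

In this section we prove Theorem \ref{thm-main} and derive recursions and closed formulas from it.

\subsection{The graph sum formula}

\begin{Proposition}\label{prop-compact}
The limits \eqref{eq-def} exist, and $\Pbar_{g,n}=P(\cM^{ct}_{g,n})$. With $d=3g-3+n$, we have $\beta^{d-j}_{g,n}=\beta^{d+j}_{g,n}\ge\beta^{d+j+2}_{g,n}$ for all $j\ge0$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem-boundary}, the map $H^k_c(M^{ct}_{g,n}[\ell])\to H^k(\overline M_{g,n}[\ell])$ has negligible kernel and cokernel. Its target is pure of weight $k$. So $\beta^{k,m}(\cM^{ct}_{g,n})=0$ for $m\ne k$, and $\beta^k_{g,n}=\beta^{k,k}(\cM^{ct}_{g,n})$. The last statement follows from Poincar\'e duality and the hard Lefschetz theorem on $\overline M_{g,n}[\ell]$.
\end{proof}

\begin{Proposition}\label{prop-stratum}
For $\Gamma\in\cT_{g,n}$ we have
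\[
P(\cM_\Gamma)=\frac{\prod_vP_{g_v,n_v}}{|\Aut(\Gamma)|},\qquad
\|\cM_\Gamma\|=\frac{\prod_v\|\cM_{g_v,n_v}\|}{|\Aut(\Gamma)|}.
\]
\end{Proposition}

\begin{proof}
The stratum $\cM_\Gamma$ is the quotient of $\prod_v\cM_{g_v,n_v}$ by $\Aut(\Gamma)$. A level structure on a curve with components $C_v$ determines an orthogonal decomposition of $(\bZ/\ell)^{2g}$, indexed by the vertices of positive genus. There are $N_g(\ell)/\prod_vN_{g_v}(\ell)$ such decompositions. After we fix a decomposition and symplectic bases of its summands, the remaining datum is a level structure on each $C_v$.

Each end vertex of a stable tree has positive genus or carries a leg. So an automorphism that fixes all vertices of positive genus is trivial, and $\Aut(\Gamma)$ acts freely on the set of decompositions. Therefore $M_\Gamma[\ell]$ is a disjoint union of
\[
\frac{N_g(\ell)}{|\Aut(\Gamma)|\prod_vN_{g_v}(\ell)}
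\]
copies of $\prod_vM_{g_v,n_v}[\ell]$. Now apply the K\"unneth formula.
\end{proof}

These two propositions and the additivity of $P$ prove \eqref{eq-tree}.

\subsection{Recursion in the genus}

For $g\ge2$, let $R_g=\sum_kr_g^kx^k$ be the part of the sum \eqref{eq-tree} for $\Pbar_g$ that comes from trees with at least one edge. Such a tree has at least two vertices of positive genus. So $R_g$ involves only the $P_{h,n}$ with $h<g$.

\begin{Theorem}\label{thm-rec}
Let $g\ge2$ and $d=3g-3$. Then $P_g=\Pbar_g-R_g$, and
\begin{align*}
\beta_g^{d+j}=\beta_g^{d-j}&=r_g^{d+j}\qquad(j\ge1),\\
\beta_g^d&=(-1)^d\Bigl(\frac{B_{2g}}{2g(2g-2)}+R_g(-1)\Bigr)-2\sum_{j\ge1}(-1)^jr_g^{d+j}.
\end{align*}
\end{Theorem}

\begin{proof}
By \eqref{eq-tree}, $\Pbar_g=P_g+R_g$. Since $\deg P_g\le d$, the polynomials $\Pbar_g$ and $R_g$ agree in degrees above $d$. Duality gives the coefficients of $\Pbar_g$ in degrees below $d$. Evaluating at $x=-1$ and using \eqref{eq-hz} gives the middle coefficient.
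\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We have proved the existence of the limits and \eqref{eq-tree}. Clearly $P_{0,3}=1$. Since $\cM^{ct}_{1,1}=\cM_{1,1}$, the polynomial $P_{1,1}$ is symmetric about degree $1$. It has degree at most $1$ and takes the value $-1/12$ at $x=-1$, so it equals $x/12$. The other assertions in 1)--3) follow from \eqref{eq-hz} and Propositions \ref{prop-degree}, \ref{prop-point} and \ref{prop-compact}. The proof of Theorem \ref{thm-rec} uses only these properties, so uniqueness follows by induction on $g$.
\end{proof}

\begin{Example}\label{ex-low}
For $g=2$ we have $R_2=\frac12P_{1,1}^2=x^2/288$. Hence
\[
\Pbar_2=\frac{x^3}{1440},\qquad P_2=\frac{x^3-5x^2}{1440}.
\]
This agrees with the classical value $\chi(\cA_2)=\zeta(-1)\zeta(-3)=-1/1440$.

For $g=3$ we have
\[
R_3=P_{2,1}P_{1,1}+\tfrac12P_{1,2}P_{1,1}^2+\tfrac16P_{1,1}^3
=\frac{3x^6+12x^5-27x^4-10x^3}{51840}.
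\]
Since $\chi(\cM_3)=1/1008$, we get
\[
\Pbar_3=\frac{89x^6}{181440},\qquad P_3=\frac{157x^6-84x^5+189x^4+70x^3}{362880}.
\]
\end{Example}

\begin{Example}\label{ex-four}
For $g=4$ we have
\begin{align*}
R_4={}&P_{3,1}P_{1,1}+\tfrac12P_{2,1}^2+\tfrac12(3x^2+8x+1)P_{2,1}P_{1,1}^2\\
&+\tfrac1{24}(16x^4+64x^3+73x^2+16x+1)P_{1,1}^4.
\end{align*}
Thus $r_4^{10}=1/4147200$ and $R_4(-1)=11747/43545600$. For $g=5$ one finds $r_5^{13}=377/1045094400$ and $R_5(-1)=-52001/174182400$. Therefore
\begin{align*}
\Pbar_4&=\frac{x^8+x^{10}}{4147200}+\frac{9257\,x^9}{21772800},\\
\Pbar_5&=\frac{377\,(x^{11}+x^{13})}{1045094400}+\frac{1865657\,x^{12}}{2874009600}.
\end{align*}
\end{Example}

\subsection{Recursion in $n$ and the functional equation}

The next proof uses the operations of adding a leg and cutting an edge, as in \cite{wz}.

\begin{Theorem}\label{thm-keel}
For $2g-2+n>0$ we have
\[
\Pbar_{g,n+1}=(x^2+2gx+1)\Pbar_{g,n}
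+\frac{x^2}2\sum_{h=0}^g\sum_{m=0}^n\binom nm\Pbar_{h,m+1}\Pbar_{g-h,n-m+1},
\]
where unstable terms are zero.
\end{Theorem}

\begin{proof}
A tree in $\cT_{g,n+1}$ is obtained from a tree $\Gamma\in\cT_{g,n}$ in one of two ways. We may attach the new leg to a vertex $v$, which multiplies the product of the vertex weights by $x^2+2g_vx+1-n_v$. Or we may insert a trivalent vertex of genus zero in an edge or a leg, which leaves the product unchanged. If $\Gamma$ has $e$ edges, these factors add up to
\[
(e+1)(x^2+1)+2gx-(2e+n)+(e+n)=x^2+2gx+1+ex^2 .
\]
The term $ex^2$ counts trees with a marked edge. Cutting that edge gives the double sum.
\end{proof}

For $g=0$ this is Keel's recursion \cite{ke}. In positive genus it gives, for example, $\Pbar_{1,2}=(x+2x^2+x^3)/12$ and $\Pbar_{2,1}=(x^3+9x^4+x^5)/1440$.

\begin{Theorem}\label{thm-manin}
The series $w=y+\sum_{2g-1+n>0}\Pbar_{g,n+1}\,t^gy^n/n!$ satisfies
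\[
w=y+\frac{(1+w)^{x^2}-1-x^2w}{x^2(x^2-1)}+\sum_{h\ge1}P_{h,1}\,t^h(1+w)^{x^2+2hx}.
\]
\end{Theorem}

\begin{proof}
Remove from a tree the vertex that carries the last leg. What remains is an unordered collection of legs and rooted trees. Hence $w=y+\sum_{h,m}P_{h,m+1}t^hw^m/m!$, summed over the stable cases. Proposition \ref{prop-point} and the binomial theorem evaluate the sum over $m$.
\end{proof}

At $t=0$ this is the equation of Getzler and Manin \cite{get,ma}.

\subsection{Closed formulas}

For $\Gamma\in\cT_{g,0}$, let $a(\Gamma)$ be the number of vertices of genus at least two, and $r(\Gamma)$ the number of vertices of genus zero. The degree of $P_{h,n}$ is at most
\[
d_{h,n}:=3h-4+2n+\epsilon_h,\qquad \epsilon_0=-2,\quad\epsilon_1=0,\quad\epsilon_h=1\ \ (h\ge2).
\]
Its coefficient in degree $d_{h,n}$ is $\iota_h\ge0$, where $\iota_0=1$. Adding over the vertices of a tree, we get
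\begin{equation}\label{eq-degree}
\deg P(\cM_\Gamma)\le\sum_vd_{g_v,n_v}=3g-4+a(\Gamma)-2r(\Gamma).
\end{equation}

\begin{Theorem}\label{thm-range}
Let $g\ge2$, $d=3g-3$ and $m=\lfloor g/2\rfloor$. Then $\beta^k_g>0$ if and only if $|k-d|\le m-1$. Moreover,
\[
\beta_g^{d\pm(m-1)}=
\begin{cases}
\dfrac{m^{m-2}}{m!\,1440^m},& g=2m,\\[3mm]
\dfrac{157\,m^{m-1}+21\,(m+1)^{m-1}}{252\cdot m!\,1440^m},& g=2m+1.
\end{cases}
\]
\end{Theorem}

\begin{proof}
Since $a(\Gamma)\le m$, \eqref{eq-degree} gives $\deg\Pbar_g\le d+m-1$. Only trees with $a=m$ and $r=0$ reach this degree; call them extremal. For $g=2m$, all their vertices have genus two. For $g=2m+1$, exactly one vertex has genus three or one, and the others have genus two. By Cayley's formula, the top coefficients in the two cases are
\[
\frac{m^{m-2}}{m!}\iota_2^m\qquad\text{and}\qquad
\frac{m^{m-2}}{(m-1)!}\iota_3\iota_2^{m-1}+\frac{(m+1)^{m-1}}{m!}\iota_1\iota_2^m .
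\]
Substituting $\iota_1=1/12$, $\iota_2=1/1440$ and $\iota_3=157/362880$ gives the formula.

By Proposition \ref{prop-compact}, it remains to show that $\beta_g^{d+m-2}>0$ for $m\ge2$. A tree that is not extremal contributes a nonnegative amount in this degree, since all $\iota_h\ge0$. An extremal tree contributes its leading coefficient times $\sigma=\sum_v\sigma_v$, where $\sigma_v$ is the ratio of the second coefficient of $P_{g_v,n_v}$ to the leading one. By Example \ref{ex-low}, for $g_v=1,2,3$ we have respectively
\[
\sigma_v=2n_v-2,\qquad 4n_v-5,\qquad 6n_v-\tfrac{84}{157}.
\]
For $g=2m$ we get $\sigma=3m-8$, which is positive for $m\ge3$. The case $g=4$ is in Example \ref{ex-four}. For $g=2m+1$, a tree with a vertex of genus three has $\sigma>3(m-1)$. A tree with a vertex $v$ of genus one has $\sigma=3m-2-2n_v\ge m-2\ge0$.
\end{proof}

\section{Large Genus Asymptotics}\label{sec5}

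In this section we prove Theorem \ref{thm-large} and Corollary \ref{cor-fixed}. Put $d=3g-3$ and
\begin{equation}\label{eq-phi}
\phi_g:=(-1)^d\chi(\cM_g)=\frac{\zeta(2g)\,(2g-1)!}{(g-1)(2\pi)^{2g}}.
\end{equation}
For $s\ge1$, let $U_{g,s}$ be the sum of $\|\cM_\Gamma\|$ over the trees $\Gamma\in\cT_{g,0}$ all of whose vertices have genus at most $g-s$. Thus $U_{g,1}$ is the sum over all trees with an edge.

\subsection{Reduction to the boundary}

Write $\beta^k(\cM_g)=\sum_m\beta^{k,m}(\cM_g)$.

\begin{Lemma}\label{lem-U}
Each of the numbers $\beta^d(\cM_g)$, $\beta^d_g$, $\iota_g$, $\|\cM_g\|$ and $\sum_k\beta^k_g$ differs from $\phi_g$ by at most $6U_{g,1}$.
\end{Lemma}

\begin{proof}
Put $U=U_{g,1}$. The long exact sequence of $M_g[\ell]\subset M^{ct}_g[\ell]$ gives
\[
\sum_k|\beta^k(\cM_g)-\beta^k_g|\le U.
\]
By Proposition \ref{prop-degree}, $\sum_{k>d}\beta^k_g\le U$. Duality then gives $\sum_{k\ne d}\beta^k_g\le2U$, and so $\sum_{k\ne d}\beta^k(\cM_g)\le3U$. Taking the Euler characteristic, we find $|\beta^d(\cM_g)-\phi_g|\le3U$, and hence $|\beta^d_g-\phi_g|\le4U$. The two total sums are therefore within $6U$ of $\phi_g$. Finally, $|\iota_g-\beta^d_g|=|r^d_g|\le U$.
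\end{proof}

\subsection{Estimates for the sum over trees}

Put $b_1=\|\cM_{1,1}\|$ and $b_h=\|\cM_h\|$ for $h\ge2$. Define $\rho_h$ by
\[
hb_h=\rho_h\,\frac{(2h-1)!}{(2\pi)^{2h}}.
\]
In what follows, $\bh=(h_1,\dots,h_k)$ runs over tuples of positive integers with sum $g$ and any length $k\ge2$. Put
\[
s(\bh)=g-\max_ih_i,\qquad W(\bh)=\frac{\prod_i(2h_i-1)!}{k!\,(2g-k)!}.
\]

\begin{Lemma}\label{lem-lagrange}
With $C_0=112$, we have
\[
U_{g,s}\le\phi_g\sum_{s(\bh)\ge s}C_0^k\,W(\bh)\prod_i\rho_{h_i}.
\]
\end{Lemma}

\begin{proof}
Give a vertex of valence $n$ the weight $z_h(2h+2)(2h+3)\cdots(2h+1+n)$ if it has genus $h\ge1$, and the weight $\|\cM_{0,n}\|=(n-1)!/2$ if it has genus zero. At $z_h=b_h$ these weights bound $\|\cM_{h,n}\|$, by Proposition \ref{prop-point}. The weighted sum $u$ of all stable trees with one leg satisfies
\[
u=Z(u)+\frac{u^2}{2(1-u)},\qquad Z(u)=\sum_{h\ge1}\frac{(2h+2)z_h}{(1-u)^{2h+3}}.
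\]
Equivalently, $u=Z(u)\varphi(u)$ with $\varphi(u)=(1-u)/(1-\frac32u)$. The coefficients of $\varphi$ are nonnegative and at most those of $(1-2u)^{-1}$.

The series $u^2/2$ counts each tree without legs once for each of its edges. By Lagrange inversion, its part of degree $k$ in the variables $z_h$ is $\frac1k[u^{k-2}](Z\varphi)^k$. Since $k\le g$, the term indexed by $\bh$ is at most
\[
\frac1k\prod_i(4h_ib_{h_i})\cdot[u^{k-2}](1-2u)^{-2g-4k}
\le\frac{4^k(14g)^{k-2}}{k\,(k-2)!}\prod_ih_ib_{h_i}
\le\frac{C_0^kg^{k-2}}{k!}\prod_ih_ib_{h_i}.
\]
To finish, note that $\phi_g\ge(2g-1)!/(g(2\pi)^{2g})$ and $(2g-1)!\ge g^{k-1}(2g-k)!$.
\end{proof}

\begin{Lemma}\label{lem-W}
Fix $K\ge1$, $0<\varepsilon\le1/4$ and $s_0\ge1$. Then:
\begin{itemize}
\item[1)] $\sum_{s(\bh)=s}W(\bh)\le(2s/g)^s$ for $1\le s\le g/4$;
\item[2)] $\sum_{s(\bh)>\varepsilon g}K^kW(\bh)=O(e^{-\varepsilon g/2})$;
\item[3)] $\sum_{s(\bh)\ge s_0}K^kW(\bh)=O(g^{-s_0})$.
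\end{itemize}
\end{Lemma}

\begin{proof}
We have $W(\bh)=1/(k!\,M)$, where $M$ is the multinomial coefficient with parts $2h_i-1$.

1) Here $k\le s+1$, so $s\le2s-k+1\le(2g-k)/2$. Therefore
\[
M\ge\binom{2g-k}{2s-k+1}\ge\binom gs\ge(g/s)^s.
\]
There are at most $k\binom{s-1}{k-2}$ tuples of length $k$, and the bound follows.

2) The tuples with $k>\varepsilon g$ contribute at most $2^g\sum_{k>\varepsilon g}K^k/k!$, which decays faster than any exponential. If $k\le\varepsilon g$, each part $2h_i-1$ is at most $(2g-k)-\varepsilon g$. So the parts can be divided into two groups, each with sum at least $\varepsilon g$, and $M\ge2^{\varepsilon g}$. These tuples contribute at most
\[
2^{-\varepsilon g}\sum_k\frac{K^kg^{k-1}}{k!\,(k-1)!}\le K\,2^{-\varepsilon g}e^{2\sqrt{Kg}}.
\]

3) Take $\varepsilon=1/(4K^2)$. By 1), the tuples with $s(\bh)=s\le\varepsilon g$ contribute at most
\[
(2K^2s/g)^s\le(2K^2s/g)^{s_0}\,2^{s_0-s}.
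\]
Sum over $s\ge s_0$, and use 2) for the remaining tuples.
\end{proof}

\begin{Proposition}\label{prop-U}
For each fixed $s\ge1$ we have $U_{g,s}=O(g^{-s}\phi_g)$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem-lagrange} and Lemma \ref{lem-W}, it suffices to show that the sequence $\rho_h$ is bounded. From \eqref{eq-phi} we have $\rho_g\le4b_g/\phi_g$. So Lemmas \ref{lem-U} and \ref{lem-lagrange} give, for $g\ge2$,
\begin{equation}\label{eq-rho}
\rho_g\le4+24\sum_{\bh}C_0^k\,W(\bh)\prod_i\rho_{h_i}.
\end{equation}

We first prove an exponential bound. By Lemma \ref{lem-W}, there is a constant $c$ with $\sum_\bh W(\bh)\le c$ for all $g$. Choose $0<\eta\le1/C_0$ with $48cC_0^2\eta\le1$, and then $L\ge1$ with $\eta L\ge\max(8,\rho_1)$. Induction with \eqref{eq-rho} gives $\rho_g\le\eta L^g$ for all $g$.

We now improve the rate. Fix $\varepsilon=1/(4L)$. If $s(\bh)=s$, then $C_0^k\prod_i\rho_{h_i}\le C_0\rho_{g-s}L^s$. By part 1) of Lemma \ref{lem-W}, the tuples with $s(\bh)\le\varepsilon g$ contribute to \eqref{eq-rho} at most
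\[
24C_0\max_{h<g}\rho_h\sum_{1\le s\le\varepsilon g}(2Ls/g)^s=O(1/g)\max_{h<g}\rho_h .
\]
Suppose that $\rho_g=O(L_1^g)$ for some $L_1\ge1$, and put $L_2=\max(1,L_1e^{-\varepsilon/2})$. By part 2), the other tuples contribute $O(L_2^g)$. So for large $g$,
\[
\rho_g\le O(L_2^g)+\tfrac12\max_{h<g}\rho_h,
\]
which implies $\rho_g=O(L_2^g)$. The number $\varepsilon$ does not depend on $L_1$. Starting from $L_1=L$, we therefore reach the rate $1$ after finitely many steps.
\end{proof}

\subsection{The Betti numbers near the middle degree}

\begin{proof}[Proof of Theorem \ref{thm-large}]
Lemma \ref{lem-U} and Proposition \ref{prop-U} give the case $j=0$ and the statement on the total sum. They also give $\iota_g=\phi_g(1+O(1/g))$ and $b_g=O(\phi_g)$. By \eqref{eq-phi}, for fixed $s$,
\begin{equation}\label{eq-ratio}
\phi_{g-s}=(\pi/g)^{2s}\phi_g\,(1+O(1/g)).
\end{equation}

Let $j\ge1$, and consider the coefficient of $x^{d+j}$ in \eqref{eq-tree}. The trees with no vertex of genus at least $g-4j$ contribute $O(g^{-4j-1}\phi_g)$, by Proposition \ref{prop-U}. For $g>8j$, every other tree has a unique vertex of genus $g-s$ with $s\le4j$. Apart from the genus of this vertex, the tree belongs to a finite list independent of $g$.

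If the large vertex has valence $n$, its weight is
\[
P_{g-s}\prod_{i=0}^{n-1}\bigl(x^2+2(g-s)x+1-i\bigr).
\]
The coefficient of this polynomial in degree $d_{g-s,n}-e$ is $O(g^eb_{g-s})=O(g^{e-2s}\phi_g)$. By \eqref{eq-degree}, the tree contributes to $x^{d+j}$ only if
\[
e:=a(\Gamma)-1-2r(\Gamma)-j\ge0,
\]
and its contribution is then $O(g^{e-2s}\phi_g)$. Since $s\ge2(a(\Gamma)-1)$ and $a(\Gamma)-1\ge j$, we have
\[
e-2s\le-3(a(\Gamma)-1)-2r(\Gamma)-j\le-4j.
\]
Equality holds only when the other vertices are exactly $j$ vertices of genus two. By Cayley's formula, these trees contribute
\[
\frac{(j+1)^{j-1}}{j!}\,\iota_2^j\,\iota_{g-2j}
\]
in total. Now use $\iota_2=1/1440$ and \eqref{eq-ratio}.
\end{proof}

\subsection{Lower bounds at fixed level}

The passage to a fixed level uses a standard inequality for $p$-group covers; compare \cite{blls}.

\begin{proof}[Proof of Corollary \ref{cor-fixed}]
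The cover $M_g[p^r]\to M_g[p]$ is Galois, and its group $Q$ is a $p$-group of order $N_g(p^r)/N_g(p)$. The module $\bF_p[Q]$ has a filtration with $|Q|$ trivial one-dimensional quotients. Hence
\[
\dim H^d(M_g[p^r];\bQ)\le\dim H^d(M_g[p^r];\bF_p)\le|Q|\dim H^d(M_g[p];\bF_p).
\]
Divide by $|Q|$ and let $r\to\infty$. Poincar\'e duality and Theorem \ref{thm-limit} give
\[
\dim H^d(M_g[p];\bF_p)\ge N_g(p)\,\beta^d(\cM_g).
\]
By Lemma \ref{lem-U} and Proposition \ref{prop-U}, $\beta^d(\cM_g)\ge(1-C/g)\phi_g$ for an absolute constant $C$. Finally, $M_g[p]$ is a classifying space for $\Mod_g[p]$, and its Euler characteristic has absolute value $N_g(p)\phi_g$.
\end{proof}

\section{Concluding Remarks}

We have obtained the following results.
\begin{itemize}
\item[1)] Spaces over $\cA_g$ carry an additive polynomial invariant that refines the orbifold Euler characteristic. On $\cM^{ct}_{g,n}$ it obeys Feynman rules of the kind proposed in \cite{wz}.
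\item[2)] The Harer--Zagier formula determines this invariant for all $g$ and $n$. It therefore determines every Betti number of $\overline M_{g,n}[\ell]$ up to an error $o(|\Sp_{2g}(\bZ/\ell)|)$.
\item[3)] In large genus, the middle orbifold Betti number is asymptotic to $|\chi(\cM_g)|$, and the others are smaller by explicit factors near the middle.
\end{itemize}

Our error terms in $\ell$ are not uniform in $g$. In particular, we do not prove that $\dim H^{3g-3}(\cM_g;\bQ)$ is itself asymptotic to $|\chi(\cM_g)|$. Theorem \ref{thm-large} and Corollary \ref{cor-fixed} are evidence for that statement.

\appendix
\section{Table of Notations}

\begin{center}
\begin{tabular}{lll}
\hline
Notation & Meaning & Location\\
\hline
$\beta^k_{g,n}$, $\Pbar_{g,n}$ & orbifold Betti numbers, their polynomial & \eqref{eq-def}\\
$N_g(\ell)$ & order of $\Sp_{2g}(\bZ/\ell)$ & \S\ref{sec2}\\
$\beta^{k,m}(\cX)$ & normalized dimension of $\gr^W_mH^k_c$ & Theorem \ref{thm-limit}\\
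$P(\cX)$, $P_{g,n}$ & orbifold Poincar\'e polynomials & Definition \ref{def-P}\\
$\|\cX\|$ & normalized total dimension of $H^*_c$ & Definition \ref{def-P}\\
$\iota_g$ & top coefficient of a vertex weight & Proposition \ref{prop-degree}\\
$R_g$ & sum over trees with an edge & Theorem \ref{thm-rec}\\
$\phi_g$ & $|\chi(\cM_g)|$ & \eqref{eq-phi}\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{ar} D. Arapura, \emph{Euler characteristics of Koll\'ar-hyperbolic varieties}, arXiv:2509.04607.
\bibitem{ap} D. Arapura, D. Patel, \emph{Nonnegativity of signed Euler characteristics of moduli of curves and abelian varieties}, arXiv:2408.15788.
\bibitem{aw} D. Arapura, B. Wang, \emph{Perverse sheaves on varieties with large fundamental groups}, arXiv:2109.07887.
\bibitem{bb} W. Baily, A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.
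\bibitem{blls} N. Bergeron, P. Linnell, W. L\"uck, R. Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014), 311--329.
\bibitem{bcps} J. Bergstr\"om, S. Canning, D. Petersen, J. Schmitt, \emph{Motivic Euler characteristics of moduli spaces of curves}, arXiv:2610.09694.
\bibitem{bh} G. Bini, J. Harer, \emph{Euler characteristics of moduli spaces of curves}, J. Eur. Math. Soc. 13 (2011), 487--512.
\bibitem{ck} J. Choi, Y.-H. Kiem, \emph{Asymptotic distributions of the Betti and Hodge numbers of $\Mbar_{g,n}$}, arXiv:2610.38161.
\bibitem{dl} L. Di Cerbo, L. Lombardi, \emph{$L^2$-Betti numbers and convergence of normalized Hodge numbers via the weak generic Nakano vanishing theorem}, arXiv:1906.06279.
\bibitem{es} G. Elek, E. Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005), 421--441.
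\bibitem{fp} N. Fullarton, A. Putman, \emph{The high-dimensional cohomology of the moduli space of curves with level structures}, arXiv:1610.03768.
\bibitem{get} E. Getzler, \emph{Operads and moduli spaces of genus $0$ Riemann surfaces}, in: The Moduli Space of Curves, Progr. Math. 129 (1995), 199--230.
\bibitem{gri} P. Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970), 125--180.
\bibitem{gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), 263--292.
\bibitem{hz} J. Harer, D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986), 457--485.
\bibitem{jz} A. Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. 29 (2019), 464--538.
\bibitem{kl} D. Kazhdan, G. Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. 53 (1979), 165--184.
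\bibitem{ke} S. Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992), 545--574.
\bibitem{la} H. Larson, \emph{Chow rings, cohomology rings, and point counts of moduli spaces of curves}, arXiv:2606.29656.
\bibitem{lu} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994), 455--481.
\bibitem{ma} Yu. Manin, \emph{Generating functions in algebraic geometry and sums over trees}, in: The Moduli Space of Curves, Progr. Math. 129 (1995), 401--417.
\bibitem{me} W. Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. 201 (1973), 239--264.
\bibitem{pu} A. Putman, \emph{The stable cohomology of the moduli space of curves with level structures}, arXiv:2209.06183.
\bibitem{re} E. Reinecke, \emph{The cohomology of the moduli space of curves at infinite level}, arXiv:1911.07392.
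\bibitem{sa1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988), 849--995.
\bibitem{sa2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.
\bibitem{st} R. Stanley, \emph{Subdivisions and local $h$-vectors}, J. Amer. Math. Soc. 5 (1992), 805--851.
\bibitem{wz} Z. Wang, J. Zhou, \emph{Orbifold Euler characteristics of $\Mbar_{g,n}$}, arXiv preprint, December 2018.

\end{thebibliography}

\end{document}
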